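\documentclass[11pt]{report}
\usepackage{amsmath,amssymb,amsthm}
\usepackage[margin=1in]{geometry}
\def\OO{\mathcal O}\def\PP{\mathbb P}\def\Sp{\mathbb S}
\def\sX{\mathcal X}\def\sM{\mathcal M}\def\sE{\mathcal E}
\def\OG{\mathsf{OG}}\def\Gr{\mathsf{Gr}}\def\CH{\mathrm{CH}}
\newtheorem{thm}{Theorem}[section]
\newtheorem{lem}[thm]{Lemma}
\newtheorem{pro}[thm]{Proposition}
\newtheorem{cor}[thm]{Corollary}
\newtheorem*{thm*}{Theorem}
\title{Hwang--Mok rigidity of rational homogeneous varieties\\ in every characteristic}
\author{Claude}
\date{Autonomous unpublished manuscript}
\begin{document}
\maketitle

\begin{abstract}
Gutt proved that a cominuscule variety has no nontrivial smooth projective degeneration when the characteristic exceeds a bound depending on the variety and on a very ample sheaf. I remove the bound, the sheaf and the cominuscule hypothesis, and allow mixed characteristic. Every $G/P$ of Picard number one is rigid over every discrete valuation ring, with the single exception of $\OG(2,7)$, which is rigid over none. The proof regards a degeneration as a non-Archimedean metric and shows that this metric comes from a point of the Bruhat--Tits building.
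\end{abstract}

\chapter{Introduction}

\section{Overview of earlier work}

Let $G$ be a split simple group and $P$ a reduced maximal parabolic subgroup. A \emph{smooth projective degeneration} of $G/P$ is a smooth projective scheme over a discrete valuation ring whose geometric generic fibre is $G/P$. It is \emph{trivial} if the geometric special fibre is $G/P$ too. Over the complex numbers the question of triviality is settled.

\begin{thm*}[Hwang--Mok \cite{HM98,HM02,HM05}]
Over $\mathbb C$, every smooth projective degeneration of $G/P\ne\OG(2,7)$ is trivial.
\end{thm*}

The exception was discovered by Pasquier and Perrin \cite{PP}; see also \cite{HL,Kuz}. Hwang and Mok follow the lines through a general point into the special fibre, and then integrate the geometric structure defined by their tangent directions.

Gutt \cite{Gutt} carried this method into characteristic $p$ for cominuscule $G/P$. He calls $G/P$ \emph{$d$-rigid} if every degeneration on which $\OO(d)$ extends to a very ample sheaf is trivial, and proves $d$-rigidity for $p$ above an explicit bound. The bound serves to exclude inseparable evaluation maps. It exceeds $e(e-1)^m$, where $m$ and $\delta$ are the dimension and degree of the variety of line tangents and $e=(d(d+1)/2)^m\delta$. In particular it grows with $d$, so that no fixed prime is covered for all degenerations. He raises the questions of small characteristic and of non-cominuscule varieties.

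\section{Main results}

We answer both questions.

\begin{thm*}
Let $R$ be any discrete valuation ring. Every smooth projective degeneration of $G/P$ over $R$ is trivial if and only if $G/P\neq\OG(2,7)$.
\end{thm*}

In particular, every cominuscule variety is $d$-rigid for all $d$ and all $p$.

Chapter 2 attaches a metric to a degeneration and describes its restriction to linear spaces and quadrics. As in the work of Hwang and Mok, limits of linear spaces are controlled by the intersection ring of the special fibre. We never need a curve to be free, so inseparability plays no role.

Chapter 3 proves a gluing theorem, which takes the place of the extension theorem of Hwang and Mok. It recognises a standard metric from its restrictions to certain small subvarieties. It is related in spirit to the recognition of flag varieties by their $\PP^1$-fibrations \cite{OSWW,GS} and to the description of epimorphisms of buildings by valuations \cite{Str}.

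Chapter 4 verifies the hypotheses. This is immediate in the simply laced case. Most of the work concerns $\OG(n,2n+3)$. There the small subvarieties can degenerate without violating any constraint of low degree, and the final obstruction is a top Chern class which vanishes for $n=2$ but not for $n\ge3$.

\section{Further directions}

Projectivity is used throughout, and we prove nothing about proper algebraic spaces or non-K\"ahler limits. We do not classify the degenerations of $\OG(2,7)$; over $\mathbb C$ this is done in \cite{HL}. Nor do we treat the exotic $G_2$-variety with non-reduced stabiliser in characteristic two \cite{Mac}.

\section{Conventions and notation}

From now on $R$ is complete, with algebraically closed residue field $k$ and fraction field $K$. We replace $K$ by finite extensions without comment. Let $F=\bar K$, with valuation ring $\OO_F$. Points and subvarieties of generic fibres are taken over $F$.

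A \emph{model} is a flat projective $R$-scheme with given generic fibre, and a subscript $0$ denotes its special fibre. Normal models may be assumed to have reduced special fibre \cite{BLR}. We write $\PP(E)$ for the space of lines in $E$ and $H$ for the hyperplane class. Simple roots are numbered as in Bourbaki. Degrees of Schubert varieties are computed by Chevalley's formula.

A \emph{norm} on an $F$-vector space is an ultrametric norm with an orthonormal basis. Any two norms have a common orthogonal basis. All functions below are definable in the valued field $F$. A definable ultrametric norm has an orthonormal basis, since this holds over a spherically complete elementary extension of $F$ (cf.\ \cite{HHM}). Hence a homogeneous function which is a norm on every two-dimensional subspace is a norm.

\chapter{Technical tools}

\section{Metrics}

A vector bundle on a model puts a norm on its fibre at each $F$-point. For a line bundle $L$, we call the resulting function on $L^{-1}$ the \emph{metric} of $L$. We write metrics multiplicatively, and $\det E$ also denotes the metric of $\det E^*$.

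On a normal model with reduced special fibre, the sections of $L^m$ are the sections on the generic fibre of supremum norm at most one. So if $L$ is ample, its metric determines the model.

A \emph{Gauss point} of $\PP^1_F$ is a norm on $F^2$ up to scalar. Each component $C$ of a semistable model of $\PP^1$ determines a Gauss point $N_C$. The metric of a line bundle $L$ on that model is a constant times $\prod N_C^{\deg_CL}$. The components with $\deg_CL\neq0$ are its \emph{atoms}.

\section{Linear spaces and quadrics}

Let $\sX$ be a projective $R$-scheme with an ample line bundle $L$. We use Fujita's inequality \cite{Fuj}, valid in every characteristic: on an integral projective variety of dimension $d$ with $L$ ample,
\[\dim\mathrm{Bs}|L|<d+L^d-h^0(L),\qquad\text{where }\dim\emptyset=-1.\]

\begin{lem}\label{lin}
Let $Z$ be a projective space or a normal quadric, and $Z\to\sX_K$ a finite morphism pulling $L$ back to $\OO(1)$. Then the normalisation $\mathcal Z$ of $\sX$ in $K(Z)$ is a projective space, respectively a quadric, over $R$, with $L=\OO(1)$.
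\end{lem}
\begin{proof}
Let $d=\dim Z$ and $V=H^0(\mathcal Z,L)\otimes k\subset H^0(\mathcal Z_0,L)$. If $\mathcal Z_0$ is integral, Fujita's inequality shows that $V$ has no base points.

Otherwise $Z$ is a quadric and $\mathcal Z_0$ has two components of degree one, meeting in codimension one. A nonzero section vanishing on one component has their intersection as its divisor on the other, so such sections span at most a line. Thus $V$ restricts to a space of dimension at least $d+1$ on each component, and again has no base points.

So $L$ defines a finite birational morphism onto a projective space, or onto a quadric whose special fibre is not a double hyperplane. The target is normal.
\end{proof}

In particular the metric of $L$ is a norm on each linear subspace of $\sX_F$.

\begin{lem}\label{mod}
Families of morphisms $\PP^r\to\sX$ pulling $L$ back to $\OO(1)$ are classified by a projective $R$-scheme $M_r$. It carries a universal family $M_r\xleftarrow{\rho}\PP(E)\xrightarrow{\pi}\sX$ with $\pi^*L=\OO(1)$, and $\det E^*$ is ample.
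\end{lem}
\begin{proof}
Such a morphism is finite and birational onto its image. Hence $\mathrm{GL}_{r+1}$ acts freely on the scheme of these morphisms equipped with an isomorphism $L|_{\PP^r}\simeq\OO(1)$. The quotient is an algebraic space of finite type, and is proper by Lemma \ref{lin}. The Chow form of the image defines a finite morphism to a projective space, given by a power of $\det E^*$.
\end{proof}

A class $\xi\in K^0(\sX)$ gives a line bundle $\det R\rho_*\pi^*\xi$ on $M_r$.

\section{Specialisation}\label{spec}

Let $X$ be a smooth model of $Y=G/P$. Restriction $\mathrm{Pic}\,X\to\mathrm{Pic}\,Y$ is bijective, so $\OO(1)$ extends to an ample $L$. There are specialisation homomorphisms from the Chow and Grothendieck rings of $Y$ to those of $X_0$, compatible with Chern classes and duals \cite[\S20.3]{Ful}. We use the same symbol for a class and its specialisation. Two consequences will be used repeatedly.

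First, if all $d$-dimensional Schubert varieties have degree divisible by $e$, then $H^d\in e\,\CH^d(Y)$. So every $d$-dimensional cycle on $X_0$ has degree divisible by $e$.

Second, each $c\in\CH^{r+1}(Y)$ gives a line bundle on $M_r$ whose degree on a curve $C$ is $\int_{\PP(E|_C)}c$. Indeed, take for $\xi$ the corresponding combination of structure sheaves of closures in $X$, and apply Riemann--Roch.

The next lemma is a form of Schwarzenberger's integrality conditions.

\begin{lem}\label{schw}
Let $\PP^r\subset Y$ be linear, with $r\ge2$, and let $\sE$ be a bundle on $Y$ with $c_{r+1}(\sE)\in2\,\CH(Y)$. Suppose $[\sE|_{\PP^r}]$ is the restriction of a class on $\PP^{r+1}$ with odd $c_{r+1}$. Then the reduction $\PP^r_k\to X_0$ does not extend to a morphism $\PP^{r+1}_k\to X_0$.
\end{lem}
\begin{proof}
Two classes in $K^0(\PP^{r+1})$ which agree on a hyperplane differ by a multiple of the class of a point. That class has $c_{r+1}=\pm r!$, which is even.
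\end{proof}

\chapter{The gluing theorem}

\section{Gluing along panels}

Let $G$ be simply connected. Recall that a \emph{chamber} is a point of $G/B$, and that a \emph{residue} of type $J$ is a fibre of the projection forgetting the nodes in $J$. A residue of type $\{i\}$ is an \emph{$i$-panel}; it maps isomorphically onto a line in $G/P_i$.

The Chevalley models of the $G/P_i$ give metrics on their ample generators. The translates of this system of metrics by $G(F)$, up to constants, are called \emph{standard}, and so are the Gauss points which they induce on panels. An apartment is \emph{adapted} to a standard system if the two are simultaneous translates of the standard apartment and the Chevalley system.

\begin{pro}\label{det}
Let $\phi_i$ be a metric on the ample generator of $G/P_i$, for each $i$. Suppose that on every $i$-panel $\phi_i$ is a norm, with determinant $c_i\prod_{j\ne i}\phi_j^{-\langle\alpha_i,\alpha_j^\vee\rangle}$ for a constant $c_i$. Then $(\phi_i)$ is standard.
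\end{pro}
\begin{proof}
As the Cartan matrix is invertible, we may rescale so that $c_i=1$. Given a standard system $(\phi_i^o)$ normalised in the same way, define a function $f$ from chambers to the coroot space by $\omega_i(f)=\log(\phi_i/\phi_i^o)$.

Let $c,c'$ be the two chambers of an $i$-panel in an adapted apartment. They are orthogonal for $\phi_i^o$, so the hypothesis gives
\[f(c')=s_if(c)+m\alpha_i^\vee,\]
where $m\ge0$, and $m=0$ exactly when they are orthogonal for $\phi_i$. Along a minimal gallery $c_0,\dots,c_d$ between opposite chambers of the apartment this yields
\[w_0f(c_d)=f(c_0)-\sum m_l\beta_l^\vee,\]
where the $\beta_l$ are the positive roots. Therefore, if $f$ vanishes at two opposite chambers, all $m_l$ vanish for every such gallery, and $f=0$ on the apartment. The two norms on any panel of the apartment then agree on a common orthogonal basis, so $f=0$ on the whole panel.

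Now choose a gallery of reduced type $w_0$ whose consecutive chambers are orthogonal for the $\phi_i$. It spans an apartment $A$. Translating by the torus of $A$, choose $\phi^o$ with $A$ adapted and $f(c_0)=0$. Then $f(c_d)=0$, so $f=0$ on $A$.

An integral root element $u$ fixes some chamber of $A$ and moves the opposite chamber within one of its panels. So $f=0$ on $uA$, and we can repeat the argument there. These elements generate the stabiliser $G(\OO_F)$ of $\phi^o$, which is transitive on chambers. Hence $f=0$.
\end{proof}

\begin{cor}\label{ranktwo}
A choice of a Gauss point on every panel is standard if it is standard on every residue of rank two.
\end{cor}
\begin{proof}
Fix a standard system $\phi^o$. For $i$-adjacent chambers $c,c'$, let $N$ represent the chosen Gauss point of their panel, and consider
\[\big(\log(N/\phi_i^o)(c')-\log(N/\phi_i^o)(c)\big)\,\alpha_i^\vee.\]
These vectors sum to zero around closed galleries in rank two residues. By the simple connectivity of buildings \cite{Tits}, they are the increments of a function $f$. Then $\phi_i=\phi_i^oe^{\omega_i(f)}$ is a metric on $G/P_i$ inducing the chosen Gauss points. The factor $c_i$ of Proposition \ref{det} is a priori a function of the chamber. It is constant on each residue of type $\{i,j\}$, hence constant.
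\end{proof}

\section{Gluing along subvarieties}

Let $Y=G/P_\alpha$ with $G$ not of type $G_2$. Let $\sX$ be a model on which $\OO(1)$ extends to an ample $L$, with metric $\phi$.

Root the Dynkin diagram at $\alpha$. The residues whose type is the path from $\alpha$ to $j$ sweep out homogeneous subvarieties $\Lambda_j\subset Y$. These are linear if the path is simply laced. If there is a double edge, from a node $\beta$ to its child $\beta'$, then $\Lambda_{\beta'}$ is an odd-dimensional quadric for $\alpha$ long, and a projective space with a symplectic form for $\alpha$ short.

If a node $i$ has two children $j,l$, then $\Lambda_i$ is some $\PP^r$, and a residue of type $\{j,l\}$ is a surface $\PP^1\times\PP^1$ in $M_r$. Call such a surface \emph{separated} if some line bundle on $M_r$ has bidegree not proportional to that of $\det E$.

\begin{lem}\label{prod}
Let $\PP^1\times\PP^1\to M_r$ be separated, and suppose each member of either ruling extends to a morphism $\PP^1_{\OO_F}\to M_r$. Then $\det E$ is a product of metrics on the two factors.
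\end{lem}
\begin{proof}
We can form line bundles of bidegrees $(e,0)$ and $(0,e)$, with $e\neq0$, whose product is a power of $\det E$. By hypothesis, the metric of each is constant along the ruling on which it has degree zero.
\end{proof}

\begin{thm}\label{glue}
Suppose that all residues of type $\{j,l\}$ as above are separated. If there is a double edge, suppose also that $\phi$ is standard on every $\Lambda_{\beta'}$. Then $\phi$ is standard.
\end{thm}
\begin{proof}
We first show, by induction along the path, that $\phi$ is standard on every $\Lambda_j$. Once this is known for $j$, let $D_j$ be the determinant of the standard norm on the span of $\Lambda_j$. It is a metric on the variety of all $\Lambda_j$.

Lemma \ref{lin} and the hypothesis cover all nodes except those beyond $\beta'$. Let $j$ be such a node, with parent $j'$. A residue of type $[\beta',j]$ is a projective space parametrising subspaces $\Lambda_\beta$, and its lines are $\beta'$-panels. So a root of $D_\beta$ is a norm on each line, hence a norm. This defines Gauss points on $j$-panels, and makes the residues of type $\{j',j\}$ standard.

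Since each $\Lambda_{j'}$ is standard, these Gauss points are also given by the restriction of $D_{j'}$. They are therefore unchanged by moves along the panels of the path not adjacent to $j$. Likewise, moves along a $j$-panel do not change the Gauss points of those panels. By Corollary \ref{ranktwo}, $\Lambda_j$ is standard.

Now give every $j$-panel the Gauss point induced by $\Lambda_j$. Rank two residues whose nodes lie on a common path from $\alpha$ are standard. For any other pair $j,l$, we must check that a move along an $l$-panel preserves the Gauss point of the $j$-panel. The move does not change $\Lambda_j$ unless $l$ is a child of a node $i$ on the path to $j$.

In that case the Gauss point is determined by $D_i$, up to a constant, on the family of $\Lambda_i$ parametrised by the branch below $i$ containing $j$. This family is connected by panels of the first node of the branch. By Lemma \ref{prod}, the move multiplies $D_i$ by a constant on each such panel, hence on the family.

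Corollary \ref{ranktwo} now gives a standard metric with the same Gauss points as $\phi$ on all $\alpha$-panels. The ratio of the two is constant.
\end{proof}

\chapter{The rigidity theorem}

\section{The setup}

Let $X$ be a smooth model of $Y=G/P_\alpha$, and $\phi$ the metric of $L$. If $\phi$ is standard, then $X$ is the Chevalley model.

The two rulings of a residue of type $\{j,l\}$ sweep out distinct Schubert varieties. By \S\ref{spec}, the separation hypothesis of Theorem \ref{glue} therefore always holds. This settles the simply laced case.

The varieties $B_m/P_m$, $C_m/P_1$ and $G_2/P_1$ are also $D_{m+1}/P_{m+1}$, $A_{2m-1}/P_1$ and $B_3/P_1$, and we treat them as such.

\section{Double edges}

\begin{pro}\label{long}
The metric $\phi$ is standard for $C_m/P_m$, $F_4/P_1$, $F_4/P_2$, and $B_m/P_i$ with $i\le m-2$.
\end{pro}
\begin{proof}
Here $\Lambda_{\beta'}$ is a quadric of dimension $2r+1$. By Lemma \ref{lin} its reduction is a quadric, and we must show that it is smooth. If it is singular, every $\PP^r$ in it lies in a $\PP^{r+1}$.

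For $C_m/P_m$ we have $r=1$, and all Schubert surfaces have even degree. For $F_4/P_1$ we have $r=2$, and the Schubert threefold has degree two. Both cases contradict \S\ref{spec}.

For $B_m/P_i$ we have $r=m-i\geq2$. The tautological quotient bundle has $c_{r+1}$ divisible by two \cite{BKT}. On $\PP^r$ its class is a constant minus $[\OO(-1)]$, so Lemma \ref{schw} applies.

For $F_4/P_2$ we have $r=1$. Let $c$ be the class dual to the Schubert quadric surface. On a quadric threefold of rank at most three the hyperplane class is twice a plane, which is incompatible with $c$. So suppose that the reduction has rank four.

Choose a point $x$ of the quadric reducing to a smooth point. The conic of lines through $x$ then breaks into two curves of degree one. It lies in a Veronese surface of lines through $x$. Let $\mathcal V$ be the normalised closure of that surface in $M_1$. Put $\psi=\det E^*$, and let $b$ be the line bundle attached to $c$. Then $2b-\psi$ is a vertical divisor $B$, and has odd degree on curves of degree one. Hence $\mathcal V_0$ is reducible.

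The Schubert threefolds of $Y$ have degrees $2,4,4$, and a component $Z$ of $\mathcal V_0$ sweeps out a cycle of degree $\psi^2\cdot Z$. So there are two components, each of degree two. Each has $h^0(\psi)\le4$, while $\psi$ has six sections on $\mathcal V$. The sections vanishing on one component thus give at least a pencil on the other, whose fixed part contains the curve $D$ along which they meet.

It follows that $\psi\cdot D=1$. On the normalisation of either component, $\psi\equiv D+D'$ with $D'$ moving and $\psi\cdot D'=1$. Hence $D^2=D'^2\ge0$. But $B$ restricts to multiples of $D$ of opposite signs on the two components. So $B\cdot D=0$, which is not odd.
\end{proof}

\begin{pro}\label{short}
The metric $\phi$ is standard for $F_4/P_3$ and for $C_m/P_i$ with $1<i<m$.
\end{pro}
\begin{proof}
Here $\Lambda_{\beta'}=\PP^{2r+1}$. It lies in a subvariety $Y'\subset Y$ parametrising isotropic planes in a symplectic space $(V,\omega)$ of dimension $2r+4$. We claim that $\phi|_{Y'}=\Lambda^2N$ for a norm $N$ on $V$.

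An isotropic three-space $B$ defines a plane in $Y'$, so it has a unique norm $N_B$ with $\Lambda^2N_B=\phi$. For an isotropic plane $S$, apply Lemma \ref{prod} to $\PP(S)$ times a line in $\PP(S^\perp/S)$. It shows that $N_B|_S$ is independent of $B\supset S$. The isotropic planes through a given vector are connected by such $B$, so the $N_B$ glue to a function $N$ on $V$.

Let $w=u+v$ with $\omega(u,v)\ne0$. Choose an isotropic plane in $\langle u,v\rangle^\perp$, and in it a vector $a\ne0$ with $\phi(a\wedge w)=N(a)N(w)$. Then
\[N(a)N(w)\le\max(\phi(a\wedge u),\phi(a\wedge v))\le N(a)\max(N(u),N(v)).\]
This proves the claim. So the normalised closure of $Y'$ is the hyperplane section of $\Gr(2,V)_R$ defined by $\omega$, scaled to be primitive.

If the reduction of $\omega$ is nondegenerate, then $\phi$ is standard on $Y'$, as required. Otherwise, let $z$ be a vector reducing to a nonzero element of its kernel. The reduction of $\PP(z^\perp/z)=\PP^{2r+1}$ then lies in a $\PP^{2r+2}$.

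For $C_m/P_i$, the bundle $S^\perp/S$ has rank $2r$, and restricts to $2r+2-[\OO(1)]-[\OO(-1)]$. For $F_4/P_3$ we have $r=1$, and a homogeneous bundle of rank three restricts to the same class plus $[\OO(-1)]$. In both cases $c_{2r+2}$ vanishes on $Y$ and is odd on $\PP^{2r+2}$, contradicting Lemma \ref{schw}.
\end{proof}

\section{The varieties $G_2/P_2$ and $F_4/P_4$}

\begin{pro}\label{g2}
The metric $\phi$ is standard for $G_2/P_2$.
\end{pro}
\begin{proof}
In $\CH(Y)$ we have $H^2=3c$ for a class $c$, and $H^4$ is even. The lines on $Y$ form a quadric $Q^5$, on which $\det E^*=\OO(3)$. The line bundle $b$ attached to $c$ satisfies $3b\equiv\det E^*$, so it is ample. By Lemma \ref{lin}, the normalised closure $\sM$ of $Q^5$ in $M_1$ is a quadric.

For a threefold $T\subset\sM_0$, the number $\int_{\PP(E|_T)}H^4=\int_T(c_1^3-2c_1c_2)(E^*)$ is congruent to $b^3\cdot T$ modulo two. So $\sM_0$ contains no $\PP^3$, and $\sM$ is smooth.

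Hence $\PP(E)$ is a smooth model of $G/B$, and the relation $b^2=bH-c$ specialises. Since $b$ is ample on the fibres of $\pi:\PP(E)\to X$, these fibres are curves. So $\pi$ is flat with fibres of $b$-degree one, and is a $\PP^1$-bundle. Line bundles on $X$ and $\sM$ are determined by their generic fibres. The metrics of $b$ and $L$ therefore satisfy Proposition \ref{det}.
\end{proof}

\begin{pro}\label{f4}
If $Y=F_4/P_4$, then $X_0\simeq F_4/P_4$.
\end{pro}
\begin{proof}
In every characteristic, the smooth hyperplane sections of $E_6/P_1$ are the varieties $F_4/P_4$. The eight-dimensional Schubert varieties of $Y$ have degrees $9$ and $12$.

The eight-dimensional quadrics in $E_6/P_1$ are parametrised by $Y^\vee=E_6/P_6$. None lies in $Y$, by the degrees just given, so they cut out a family of quadrics $Q^7\subset Y$. This family is given by a bundle $U$ of rank nine on $Y^\vee$ and a quadratic form on $U$ with values in a line bundle $\mu$. Here $\det U=\OO(-5)$ and $\mu=\OO(-1)$.

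A four-dimensional linear section of $Q^7$ has as its class the sum of the two Schubert classes of $\PP^4$'s, which is not divisible by two. Hence every limit of the $Q^7$ given by Lemma \ref{lin} has rank at least eight, and maps birationally onto its image. The proof of Lemma \ref{mod} therefore applies. It gives a normal model $\sM$ of $Y^\vee$ over which $U$, $\mu$ and the family extend, with the Chow line bundle $(\det U^*)^2\otimes\mu$ ample.

Consider a component of a semistable model of a line of $Y^\vee$, and let $d,e$ be the degrees of $U^*,\mu$ on it. It sweeps out a cycle of degree $2d+e\ge0$, which is divisible by three. These degrees sum to $9$, and the $e$ sum to $-1$.

Suppose $e<0$. A summand of $U$ of positive degree would then be isotropic, contradicting the nefness of $L$. The $8\times8$ minors of the polar form give a nonzero section of $\mathrm{Sym}^2U\otimes(\det U^*)^2\otimes\mu^8$, so $d\ge-4e$. Thus $2d+e\ge-7e$, which forces $e=-1$ and $2d+e=9$. All other components are then contracted in $\sM$.

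So $\det U$ and $\mu^5$ have proportional metrics, and $\mu^{-1}$ is ample. The space $\CH^4(Y^\vee)_{\mathbb Q}$ is spanned by $H^4$ and $\mathrm{ch}_4(U)$, because the Weyl group of $E_6$ has no basic invariant of degree three or four. Hence $\chi(U)$ differs on the two kinds of $\PP^4\subset Y^\vee$. The line bundle $\det R\rho_*\pi^*U$ thus verifies the separation hypothesis for $\sM$. By Theorem \ref{glue}, $\sM$ is the Chevalley model.

The half-discriminant is a section of $\mu^{-1}$. Let $\mathcal D$ be the closure of its zero locus in $Y^\vee$, a hyperplane section of $\sM$. Over $\mathcal D$ the quadrics have rank eight. Their vertices form a line subbundle $\kappa\subset U$ with $\kappa^2=(\det U)^2\otimes\mu^{-8}=\mu^2$. This gives a finite morphism $\mathcal D\to X$. It is birational, since both sides have degree $78$, and so is an isomorphism. Thus $X_0$ is a smooth hyperplane section of $E_6/P_6$.
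\end{proof}

\section{The varieties $\OG(n,2n+3)$}

\subsection{The spinor variety}

Let $Y=\OG(n,2n+3)$ with $n\ge3$. We use the letters $A,S,W$ for isotropic subspaces of dimensions $n-1,n,n+1$, and $S,W$ also for the tautological bundles. The $W$ form the spinor variety $\Sp$, with tautological line bundle $\sigma$ and hyperplane class $h$. We recall the following facts.
\begin{itemize}
\item The $W\supset S$ form a \emph{special line} $\ell_S=\PP(\Sigma_S)\subset\Sp$. The bundle $\Sigma$ on $Y$ has determinant $L^{-1}$.
\item The $W\supset A$ form a linear space $\PP^3_A\subset\Sp$ with a symplectic form $\omega$. Its isotropic lines are the $\ell_S$ with $S\supset A$, and form a quadric threefold $Q_A\subset Y$. Every line of $\Sp$ lies in some $\PP^3_A$.
\item The special lines through $W$ fill a linear space $\PP(U_W)=\PP^{n+1}\subset\Sp$. Its planes through $W$ are the polar planes $W^{\perp_A}\subset\PP^3_A$, for $A\subset W$.
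\item The $S\subset W$ form a linear space $\PP(E_W)\subset Y$, where $E=\sigma\otimes U/\sigma$. Over $\PP^3_A$, the bundle $E$ contains $E_A=\sigma\otimes\sigma^\perp/\sigma$.
\end{itemize}
Let $M$ be the closure of $\Sp$ in $M_n$. We have $c(W^*)\equiv1$ modulo two \cite{BKT}, hence $c(S^*)\equiv(1+H)^{-1}$. Therefore
\begin{equation}\label{even}
H^{n+1}\in2\,\CH(Y),
\end{equation}
and $\theta=\frac12(c_1c_2-c_3)(S^*)$ is an integral class. On $\PP(E)$ over $M$, write
\[c_2(\Sigma)=bH+\gamma,\qquad\theta=\eta H^2-\zeta H+\cdots,\]
with coefficients in the operational Chow ring of the base. By \S\ref{spec}, $b$ and $\eta$ are numerically the classes of line bundles. On $\Sp$, the relation $[S^*]=[W^*]-[\OO(2h-H)]$ gives $\eta=h$ and $\zeta=2h^2$; also $b=h$. For a surface $Z\to M_0$ and a subbundle $D\subset E|_Z$ of rank two,
\begin{equation}\label{theta}
\int_{\PP(D)}\theta=\int_Z\big(\eta\,c_1(D^*)-\zeta\big).
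\end{equation}

\begin{lem}\label{curve}
Let $C=\PP^1\to M_0$. Let $j$ be the degree of $E^*|_C$, and $r$ the number of its trivial summands. Then $r\ge n+1-j$, and $r!$ divides $j$. If $r\ge2$ then $b\cdot C=0$, and if $r\ge3$ then $\eta\cdot C=0$.
\end{lem}
\begin{proof}
The inequality holds because $E^*$ is nef. The subvariety $C\times\PP^{r-1}\subset\PP(E|_C)$ is contracted to $\PP^{r-1}$, which gives the last sentence.

The class $\xi=[S^*]-(n+1)+[\OO(-H)]$ vanishes on a fibre $\Phi$ and on $C\times\PP^{r-1}$. So it is a combination of the classes $[\OO_\Phi](1-[\OO(-H)])^l$ with $l\ge r$. Since $c(\OO_\Phi(-u))=1+\Phi/(1-uH)$, the Chern classes of these have coefficients $\sum_u(-1)^u\binom luu^s$, which are divisible by $l!$. Hence $0=c_{n+1}(S^*)\equiv H^{n+1}=j$ modulo $r!$.
\end{proof}

\subsection{Two norms}

Since $c_2(\Sigma)$ has degree one on a hyperplane section of $Q_A$, the reduction of $Q_A$ has rank at least four. Its model is then $xy+zw+\epsilon u^2=0$, a hyperplane section of the smooth quadric $\Gr(2,4)_{\OO_F}$. So $\phi|_{Q_A}=\Lambda^2N$ for a norm $N$ on the space underlying $\PP^3_A$. In an orthonormal basis,
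\begin{equation}\label{omega}
\omega=\epsilon\,e_1^*\wedge f_1^*+e_2^*\wedge f_2^*,\qquad0<|\epsilon|\le1.
\end{equation}
Let $N'(v)=\|\omega(v,\cdot)\|$ be the dual norm. Up to constants, $\Lambda^2N'=\phi$ on $Q_A$ as well, and $\det E_A=NN'$.

Call $A$ \emph{singular} if $|\epsilon|<1$. Otherwise $N'=N$. For singular $A$, let $\lambda$ be the reduction of the line $\langle e_1,f_1\rangle$. Call a plane in $\PP^3_A$ \emph{exotic} if its reduction, with respect to $N$, contains $\lambda$.

For singular $A$, the class $c_2(\Sigma)$ has degrees $\nu$ and $1-\nu$ on the two kinds of planes in the reduction of $Q_A$. Computing $b$ on $\PP(E_A)$ shows that its metric on $\PP^3_A$ is $N^\nu N'^{1-\nu}$, for a suitable labelling. Exchanging $N$ and $N'$ if necessary, we arrange that $\nu\ge1$. For nonsingular $A$ put $\nu=1$.

On each line, $N$ is then the unique atom of $b$ of positive degree. So $N|_{\ell_S}$, normalised to have determinant $\phi$, is independent of $A\subset S$. Any two hyperplanes of $W$ contain a common $A$. The norms therefore glue to a metric $N$ on $\Sp$. It is a norm on every linear subspace, and it induces the norm of $E$.

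On a line of $\Sp$, the bundle $\det E^*$ has degree $2n$. By Lemma \ref{curve}, the atom $N$ takes degree at least $n$. Any other atom has degree $j\le n$ with $(n+1-j)!$ dividing $j$, so $j>n/2$. Hence there is at most one other atom.

\begin{lem}\label{two}
On every linear subspace $\Pi\subset\Sp$ we have $\det E=N^{2n-j}(N^*)^j$, for a norm $N^*$ and an integer $j$ with $n/2<j\le n$.
\end{lem}
\begin{proof}
We have just shown this for lines. Let $g=\log(\det E/N^{2n})$. It comes from a vertical divisor on a model, so attains its minimum, say at $p$. Normalise so that $g(p)=0$ and $N(p)=1$, and let $V$ be an orthogonal complement of $p$. For $v\in V$ with $N(v)\le1$, the case of lines gives
\[g(p+v)=j_v\log\max(1,\varrho(v)),\]
where $\varrho\ge N$ is homogeneous and $j_v$ depends only on the direction of $v$.

On any line, a sublevel set of $g$ is empty, a disc, or the whole line. So for $c\ge0$ the set $\{v:N(v)\le1,\ g(p+v)\le c\}$ is an $\OO_F$-module. Its gauge
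\[\varrho_c(v)=\max\big(N(v),e^{-c/j_v}\varrho(v)\big)\]
is therefore ultrametric. In particular $\varrho$ is a norm.

Suppose that $j_v<j_w$, with $\varrho>N$ at both $v$ and $w$. Scale $w$ so that $\varrho(w)$ is slightly less than $\varrho(v)$. As a function of $c$, $\log\varrho_c(v+w)$ then has two different negative slopes, contrary to the formula for $\varrho_c$. So $j_v$ is a constant $j$ wherever it matters. Take $N^*(xp+v)$ proportional to $\max(|x|,\varrho(v))$.
\end{proof}

Call $\Pi$ \emph{split} if $N^*$ is not proportional to $N$. Choose a common orthogonal basis $v_1,v_2,\dots$ on which $\log(N/N^*)$ takes values $a_1\ge a_2\ge\cdots$. The spans of the $v_l$ with $a_l\geq a$ reduce, with respect to $N$, to a chain of \emph{flats}. The smallest is the \emph{deepest flat}.

The normalised closure $\sM$ of $\Pi$ in $M$ is the closure of the diagonal in the product of the projective spaces defined by $N$ and $N^*$, since both models are polarised by $\det E^*$. Let $h,h^*$ be the two hyperplane classes on it. Its special fibre is described in \cite{CHSW}: there is one component over each flat, and the one over the whole space is the \emph{main component}.

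The fibres of the first projection are linear spaces. We call the lines in them \emph{vertical}. They form a connected family, so $\eta$ has the same degree $\tau$ on all of them. Restricting to lines of $\Pi$, we get
\[\eta=(1-\tau)h+\tau h^*.\]
Split subspaces of $\Pi$ have the same $j$ and $\tau$ as $\Pi$.

We need two kinds of planes.
\begin{itemize}
\item \emph{Point type}, $a_1>a_2=a_3$. The main component is the blow-up of $\PP^2$ at the deepest point, with $h^*$ the projection from that point. The other component is a $\PP^2$, on which $h=0$.
\item \emph{Line type}, $a_1=a_2>a_3$. The main component is a $\PP^2$, on which $h^*=0$. The other component is an $\mathbb F_1$, ruled by vertical lines.
\end{itemize}
For three distinct values the components are $\PP^2$, $\PP^1\times\PP^1$ and $\PP^2$.

\begin{lem}\label{tune}
\begin{enumerate}
\item If $a_1>a_3$ on $\PP^3_A$, it contains a plane of point type with deepest point $v_1$.
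\item If $a_2>a_{n+2}$ on $\PP(U_W)$, then for some $A\subset W$ the plane $W^{\perp_A}$ is split and $\PP^3_A$ contains a plane of line type.
\item If $\PP^3_A$ is split, it contains a split special line $\ell_S$. For any split $\ell_S$, some $A'\subset S$ is singular.
\end{enumerate}
\end{lem}
\begin{proof}
Take the bases orthonormal for $N$.

(1) Use $\langle v_1,v_2+cv_4,v_3\rangle$ with $\log|c|=a_4-a_3$.

(2) Consider a plane containing $W,v_1,v_2$. If its two smallest values agree, then $\log(N/N^*)\ge a_2$ on it; in that case take instead the plane spanned by $v_{n+2}$ and a line through $W$ in it. Either way, some $W^{\perp_A}$ has $a_2>a_3$. Then $a_2>a_4$ on $\PP^3_A$. In a basis of the latter, use $\langle v_2,v_3,v_4\rangle$ if $a_2=a_3$, and otherwise $\langle v_1+cv_4,v_2,v_3\rangle$ with $\log|c|=a_4-a_2$.

(3) Special lines connect $\PP^3_A$, which gives the first claim. If no $A'\subset S$ is singular, then each $\det E_{A'}$ is proportional to $N^2$ on $\ell_S$. So the norm on $E/L_S^{-1}\simeq\sigma^2\otimes S^*$ is $N^2$ times a fixed norm, and $\ell_S$ is not split.
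\end{proof}

\subsection{An identity on planes}

Let $\Pi\subset\PP^3_A$ be a plane and $Z$ a component of $\sM_0$. Let $h'$ be the pullback of the hyperplane class under the rational map from $Z$ to the projective space defined by $N'$. We compute with $h'$ on a modification of $Z$ where this map is regular and $E_A$ extends to a subbundle of $E$.

If $A$ is nonsingular then $h'=h$. If $A$ is singular then, over the complement of $\lambda$, the map is the projection from $\lambda$. So $h'=0$ on the main component of an exotic plane. On the main component of any other plane, $\int hh'=1$.

\begin{lem}\label{ident}
We have
\[\int_Z\zeta=\int_Z\eta(h+h'),\qquad\sum_Z\int_Z\zeta=2,\qquad\sum_Z\int_Z\eta h'=1.\]
If $A$ is singular, the deepest flat of $\PP^3_A$ is contained in $\lambda$.
\end{lem}
\begin{proof}
The threefold $\PP(E_A)$ over $Z$ maps to the reduction of $Q_A$, which is irreducible. The class $\theta$ has degree zero there, because $S^*|_{Q_A}$ is $\OO(1)$ plus a trivial class. As $c_1(E_A^*)=h+h'$, the first formula follows from \eqref{theta}. The sums of $\int_Z\zeta$ and of $\int_Z\eta h$ take their generic values $2$ and $1$, giving the other two.

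On an exotic plane, $h'=0$ on each component whose flat is not contained in $\lambda$. By the third formula some flat lies in $\lambda$, hence so does the deepest. Every point of $\PP^3_A$ lies in an exotic plane, and the last statement follows.
\end{proof}

\begin{pro}\label{dirac}
Every split line has $j=n$.
\end{pro}
\begin{proof}
Suppose not. By Lemma \ref{tune}(3), there is a singular $A$ such that $\PP^3_A$ is split with $j<n$. By Lemma \ref{curve}, $E$ has at least two trivial summands on each vertical line.

\emph{Step 1: $\tau\ne0$.} Otherwise $\eta=h$. On an exotic plane, $h'=0$ on the main component. On any other component $Z$, either $h=0$, or $h$ is the class of a ruling by vertical lines. In the second case, trivial summands give a subbundle $D$ of rank two on a modification of $Z$, trivial on the general ruling. The threefold $\PP(D)$ is contracted in $X_0$. So \eqref{theta} gives $\int_Z\zeta=0$, and therefore $\int_Zhh'=0$. This contradicts the third formula of Lemma \ref{ident}.

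By Lemma \ref{curve}, it follows that $E^*$ has type $(0,0,1,\dots,1)$ on every vertical line. Thus $j=n-1$, this number is even, and $n$ is odd.

\emph{Step 2: a parity.} Consider a plane of point or line type with these values of $j$ and $\tau$, lying in any $\PP^3_{A'}$. Let $Z_1$ be its main component and $Z$ the other. Let $Z'\simeq\mathbb F_1$ be $Z$ or a blow-up of $Z$ at one point, and let $t$ be the class of its ruling. On $Z'$ there is an exact sequence
\[0\to D\to E\to Q\otimes\OO(-h^*)\to0,\]
where $D$ and $Q$ come from the base of the ruling and have ranks $2$ and $n-1$.

Write $c_1(D^*)=lt$ and $c_1(Q^*)=qt$. Then $l\ge0$, and $l+q$ is $0$ or $n+1$, hence even. We have
\[c_2(E)=\tbinom{n-1}2+(n-2)q+(n-1)l.\]
By \eqref{even}, $c_1(E)^2-c_2(E)$ is even, and so $c_2(E)$ is even. Moreover $\PP(D)$ is contracted, so $\int_Z\zeta=\tau l$ by \eqref{theta}. With Lemma \ref{ident}, this gives
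\[l\equiv\tbinom{n-1}2\pmod2,\qquad\tau l=2-\int_{Z_1}\eta(h+h').\]

For line type, $\eta=(1-\tau)h$ on $Z_1$, so $\tau l$ is $2\tau$ or $1+\tau$. Hence $l\in\{0,2\}$.

For point type with deepest point on $\lambda$, we have $h'=h^*$ or $h'=0$ on $Z_1$. So $\tau l$ is $\tau$ or $1$, and $l=1$.

\emph{Step 3: the contradiction.} By Lemmas \ref{ident} and \ref{tune}(1), $\PP^3_A$ contains a plane of the second kind. Write it as $W^{\perp_A}$. By the parity, no plane of line type with these $j,\tau$ lies in any $\PP^3_{A'}$. So $a_2=a_{n+2}$ on $\PP(U_W)$, by Lemma \ref{tune}(2).

The other component of $\PP(U_W)$ is therefore a $\PP^{n+1}$, all of whose lines are vertical. The lines through a point of it form a $\PP^n$. Their trivial summands define a morphism $\PP^n\to\Gr(2,n+1)$ of degree $l=1$. But for $n\ge3$ this Grassmannian contains no linear $\PP^n$.
\end{proof}

So $\det E=(NN^*)^n$ defines a metric $N^*$ on all of $\Sp$, which is a norm on every linear subspace.

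\begin{pro}\label{point}
We have $\nu=1$ for every $A$, and no $\PP^3_A$ contains a plane of line type. Hence $a_2=a_{n+2}$ on every $\PP(U_W)$.
\end{pro}
\begin{proof}
If $\nu=1$ and there is a plane of line type, let $Z\simeq\PP^2$ be its main component.

If $\nu\ge2$, then $N'$ is an atom of $b$ on every line where it differs from $N$. So $N^*$ is proportional to $N'$ on these lines, hence on $\PP^3_A$. The planes $\langle e_1,f_1,e_2\rangle$ and $\langle e_2,f_2,e_1\rangle$ then have components $\PP^2$ on which $b$ has degrees $\nu$ and $1-\nu$. Exchange $N$ and $N'$ if necessary, so that $\nu$ is odd, and let $Z$ be the corresponding component. The sign of $\nu$ is not used below.

In either case $b=\nu h$ on $Z$ with $\nu$ odd, and $E^*$ has degree $n$. By Lemma \ref{curve}, $\sE=E(1)$ has type $(1,0,\dots,0)$ on every line of $Z$.

Multiplication by any nonzero linear form $H^1(\sE(-2))\to H^1(\sE(-1))$ is then surjective, with kernel of dimension at most one. A net of such matrices must drop rank unless the target is zero. Also $H^2(\sE(-2))=0$. So $\sE$ is $0$-regular, hence globally generated. As $c_1(\sE)=1$, it comes from a linear plane in a Grassmannian. Thus $E$ is $\OO\oplus\OO(-1)^n$ or $T(-2)\oplus\OO(-1)^{n-1}$.

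In the first case the section $\PP(\OO)$ is contracted, so $\int_Z\gamma=0$. The degree of $\PP(E_A)$ over the reduction of $Q_A$ is then
\[\int_{\PP(E_A)}c_2(\Sigma)H=\nu\int_Zh(h+h').\]
For an exotic plane the degree is zero and the right side is $\nu$. For any other plane the right side is $2\nu$, while the degree is at most one, since the map is birational on generic fibres. Both are impossible.

In the second case, $\PP(T(-2)\oplus\OO(-1))$ contracts to $\Gr(2,4)$. We obtain a morphism $\Gr(2,4)\to X_0$, under which $c_2(\Sigma)$ has degrees $0$ and $\nu$ on the two kinds of planes. Put $p=H^2-4c_2(\Sigma)$. Then $\mathrm{ch}(\Sigma\otimes\Sigma^*)=4+p+p^2/12$, and Riemann--Roch on $\Gr(2,4)$ gives
\[\chi(\Sigma\otimes\Sigma^*(-2))=\tfrac1{12}\int(p^2-pH^2)=\tfrac13\nu(4\nu-1),\]
which is odd. On the other hand, $[\Sigma\otimes\Sigma^*]=2n+4-[S]-[S^*]$ in $K^0(Y)$. We have $\chi(\OO(-2))=0$, and $\chi(S(-2))=\chi(S^*(-2))$ by Serre duality. So the same number is even, a contradiction.

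The last statement follows from Lemma \ref{tune}(2).
\end{proof}

\subsection{Identification with the model}

\begin{pro}\label{std}
The metric $N^*$ is standard.
\end{pro}
\begin{proof}
We first show that $N^*$ is self-dual, up to a scalar, on every $\PP^3_A$. If $\PP^3_A$ is not split, then $A$ is nonsingular by Lemma \ref{ident}, and $N^*$ is proportional to $N=N'$. So suppose it is split.

Every split plane in any $\PP^3_A$ now has point type. Let $Z$ denote its other component. Then $\int_Z\zeta=\tau\int_Zh^*h'$. If the plane is exotic, this number is $1$ by Lemma \ref{ident}.

Choose $\ell_S\subset\PP^3_A$ and a singular $A'\subset S$ by Lemma \ref{tune}(3). For general $W\in\ell_S$, the plane $W^{\perp_{A'}}$ is exotic. Both it and $W^{\perp_A}$ contain $\ell_S$. Their components $Z$ are planes in the other component $\PP^{n+1}$ of $\PP(U_W)$, so they have the same $\int_Z\zeta$. Hence $h'\ne0$ on the component $Z$ of $W^{\perp_A}$. As $h=0$ there, $A$ is singular.

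Up to a scalar, the lattice of $N^*$ is obtained from that of $N$ by adjoining one vector $z/\epsilon^*$, where $N(z)=1>|\epsilon^*|$. By Lemma \ref{ident}, $z$ reduces into $\lambda$. We may therefore choose the basis in \eqref{omega} so that $z=e_1+ce_2$ with $|c|<1$.

The plane $\langle e_1,f_1,e_2\rangle$ is exotic, so $h'\neq0$ on its component $Z$. In coordinates $y_1,y_2$ on $Z$, the map defining $h'$ is the reduction of
\[[\epsilon:\epsilon\epsilon^*y_1:c+\epsilon^*y_2].\]
It is nonconstant only if $|\epsilon|=|\epsilon^*|\ge|c|$. So the lattice of $N^*$ has basis $e_1/\epsilon,f_1,e_2,f_2$, on which $\omega$ is unimodular.

Now $N^*$ induces a norm on each $E_W$, hence Gauss points on the panels of types $1,\dots,n$. It also gives Gauss points on the special lines, which are the $(n+1)$-panels. The residues with both nodes at most $n$ are standard. Those of type $\{n,n+1\}$ are standard by self-duality.

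For $i<n$, a move along an $i$-panel does not change $\ell_S$. By self-duality, the induced norm on $E/L_S^{-1}$ along $\ell_S$ is $(N^*)^2$ times a fixed norm, as in Lemma \ref{tune}(3). So a move along $\ell_S$ does not change the Gauss points of the $i$-panels. Corollary \ref{ranktwo} applies.
\end{proof}

\begin{pro}\label{og}
The metric $\phi$ is standard for $\OG(n,2n+3)$ with $n\ge3$.
\end{pro}
\begin{proof}
It suffices to show that $f=\log(N/N^*)$ is constant. Let $\Sp_k$ be the special fibre of the Chevalley model defined by $N^*$.

The determinant of $N$ on $U$ is $\det E/N^n=(N^*)^n$. Up to a constant, so is the determinant of the standard metric $N^*$ on $U$. By Proposition \ref{point}, the quantity
\[\max_{\PP(U_W)}f+(n+1)\min_{\PP(U_W)}f\]
is therefore independent of $W$. Moreover, $f$ attains its minimum over $\PP(U_W)$ on a hyperplane, hence on every line of $\PP(U_W)$.

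If $W,W'$ are collinear, then $\PP(U_W)$ and $\PP(U_{W'})$ share a line, so the two minima agree. Thus the minimum and the maximum are both independent of $W$. In particular, $f$ attains its global maximum on every $\PP(U_W)$.

Suppose $f$ is not constant. Since $nf=\log(\det E/(N^*)^{2n})$ and $\det E^*$ is ample on $M$, the points where $f$ is not maximal are exactly those reducing into a proper closed subset $B\subset\Sp_k$, the base locus of a linear system. By the above, $B$ meets every line of $\Sp_k$, and meets it in a single point unless it contains it.

So $B$ has a divisorial component. The tangent directions of lines span the tangent space, so some line meets this component transversally at a general point. The component is therefore a hyperplane section. It contains no $\PP(U_W)$, so its equation gives a nowhere vanishing section of $U^*$. Hence
\[0=c_{n+2}(U^*)=h\,c_{n+1}((U/\sigma)^*).\]

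On a linear $\PP^{n+1}\subset\Sp$ we have $[U]=1+[T(-2)]$, so $c(U/\sigma)=(1-h)^{n+1}/(1-2h)$. This gives $c_{n+1}(U/\sigma)\neq0$. For $n\ge3$ we have $2(n+1)<\dim\Sp=(n+1)(n+2)/2$. The Chow ring is the cohomology ring of the complex spinor variety, so multiplication by $h$ is injective on $\CH^{n+1}(\Sp)$ by the hard Lefschetz theorem. This is a contradiction.
\end{proof}

\section{Conclusion}

\begin{thm}
Let $R$ be any discrete valuation ring, $G$ a split simple group and $P$ a reduced maximal parabolic subgroup. Every smooth projective degeneration of $G/P$ over $R$ is trivial if and only if $G/P\ne\OG(2,7)$.
\end{thm}
\begin{proof}
Triviality can be checked after extending $R$. So we may assume that $R$ is complete with algebraically closed residue field, and that the generic fibre is $G/P$. Theorem \ref{glue} and Propositions \ref{long}, \ref{short}, \ref{g2}, \ref{f4} and \ref{og} then cover every case except $B_3/P_2=\OG(2,7)$.

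For $Y=\OG(2,7)$ we check that the Pasquier--Perrin degeneration, in a form close to that of \cite{Kuz}, exists over any $R$. Here $\Sp=Q^6$, and each $U_W$ is maximal isotropic. Let $s$ be the linear form dual to a non-isotropic vector over the residue field. It cuts out a smooth $Q^5$, and is nonzero on every $U_W$.

The pairs $(W,S)$ with $W\in\ell_S\cap Q^5$ form a $\PP^2$-bundle $\tilde Y\to Q^5$. Those with $\ell_S\subset Q^5$ form a $\PP^1$-subbundle. It follows that the zero locus $Y'$ of $s$, viewed as a section of $\Sigma^*$, is smooth of codimension two, and that $\tilde Y$ is the blow-up of $Y$ along $Y'$.

Blow up $Y_R$ along $Y'$ in its special fibre, with exceptional divisor $D$. The new special fibre is $\tilde Y\cup D$. The bundle $L-D$ is globally generated, and contracts exactly the curves in the fibres of $\tilde Y\to Q^5$. The normal bundle of $\tilde Y$ is $\OO(-1)$ on these fibres. So the contraction is a smooth blow-down to a regular model $X$.

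Its special fibre $X_0$ is the image of $D$. It is smooth along the centre $Q^5$, because $D$ meets each contracted plane transversally in a line. A line in $Q^5$ has anticanonical degree $4$ in $X_0$ and $5$ in $Q^5$. So the tangent bundle of $X_0$ is not globally generated, and $X_0\not\simeq\OG(2,7)$.
\end{proof}

\end{document}
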